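\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\chab}{\mathscr{C}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\title{The homotopy groups of the space of closed subgroups of $\R^n$}
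\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kloeckner proved that the Chabauty space of $\R^n$ is simply connected.
We describe all its homotopy groups, away from a finite set of primes that
depends only on $n$. Once these primes are inverted, the space is the base of a
principal $\SU(n)$-fibration whose total space is a finite wedge of spheres, and
its loop space splits accordingly. We count the spheres in terms of the Betti
numbers of the groups $\GL(q;\Z)$, $q\leqslant n$. Finally, we show that the
excluded primes cannot be chosen independently of $n$.
\end{abstract}

\maketitle

\section{Introduction}

The closed subgroups of $\R^n$ are the points of a compact metrizable space
$\chab(\R^n)$, the \emph{Chabauty space} \cite{Chabauty}. Two subgroups are close
when, inside a large ball, each lies in a small neighborhood of the other.
The space $\chab(\R)$ is a segment, and Hubbard and Pourezza \cite{HP} found that
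$\chab(\R^2)$ is a $4$-sphere. In higher dimension singularities appear, and our
starting point is the following result of \cite{Kloeckner}.

\begin{theoalph}[Kloeckner]\label{theo:K}
The space $\chab(\R^n)$ is Goresky--MacPherson stratified and simply connected.
\end{theoalph}

Kloeckner's proof pushes loops off the subgroups of lower rank, and he observes
that it cannot reach $\pi_2$. Our goal is to treat all the groups $\pi_k$ at once,
with no restriction on $k$ in terms of $n$. When $n=2$ the Hopf fibration
$\SU(2)\to S^7\to S^4$ gives $\Omega\chab(\R^2)\simeq\SU(2)\times\Omega S^7$.
Our main result is that such a fibration exists in every dimension.

\begin{theoalph}\label{theo:main}
For each $n\geqslant2$ there are a finite wedge $W_n$ of simply connected spheres
and an integer $N\geqslant1$ such that, after inverting $N$, there is a homotopy
fibration
\[W_n\longrightarrow\chab(\R^n)\longrightarrow B\SU(n)\]
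and an equivalence $\Omega\chab(\R^n)\simeq\SU(n)\times\Omega W_n$.
In particular, for all $k\geqslant2$,
\[\pi_k(\chab(\R^n))[1/N]\cong\big(\pi_{k-1}(\SU(n))\oplus\pi_k(W_n)\big)[1/N].\]
\end{theoalph}

Let $w_n(t)$ be the polynomial in which the coefficient of $t^d$ is the number of
$d$-spheres of $W_n$, and put $\sigma_n(t)=\prod_{j=2}^n(1+t^{2j-1})$.

\begin{theoalph}\label{theo:count}
Let $n\geqslant 2$.
\begin{enumerate}
\item The polynomial $w_n$ is given by an explicit formula
(Proposition \ref{prop:count}) in the Betti numbers of the groups $\GL(q;\Z)$,
$q\leqslant n$, with trivial and determinant coefficients. The ranks $r_k$ of the
groups $\pi_{k+1}(\chab(\R^n))$ are determined by
\[\prod_{k\text{ odd}}(1+t^k)^{r_k}\prod_{k\text{ even}}(1-t^k)^{-r_k}
=\frac{\sigma_n(t)}{1-w_n(t)/t}.\]
\item If $n\geqslant3$, then $\pi_{2n+1}(\chab(\R^n))$ is infinite and
$r_1+\dots+r_k$ grows exponentially with $k$.
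\item The wedge $W_n$ is $2n$-connected. Hence for $k\leqslant2n$ the group
$\pi_k(\chab(\R^n))$ has rank one if $k\in\{4,6,\dots,2n\}$ and is finite
otherwise, and the $2n$-connected cover of $\chab(\R^n)$ is rationally $W_n$.
\end{enumerate}
\end{theoalph}

Part (3) uses the Church--Farb--Putman vanishing conjecture, proved in a recent
preprint of Deng \cite{Deng}. Nothing else depends on that work.

One would like to take $N=1$, as for $n=2$. This is impossible in general. Since
there are infinitely many irregular primes, the next result even rules out any
$N$ independent of $n$. We obtain no upper bound on $N$.

\begin{theoalph}\label{theo:primes}
Let $\ell$ be an irregular prime. For all large $n$, any integer $N$ as in
Theorem \ref{theo:main} is divisible by $\ell$.
\end{theoalph}

Here is an outline of the proof of Theorem \ref{theo:main}. Homotheties define a
flow on $\chab:=\chab(\R^n)$, and its broken orbits provide a model of $\chab$
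lying over the simplex $\Delta^n$. On this model we construct classes
$c_2,\dots,c_n$ of degrees $4,\dots,2n$, and we study their homotopy fiber.
The simplex contains $n$ disjoint hypersurfaces, which we call walls. If every
cohomology class of the fiber can be concentrated on the walls, then all products
vanish at the level of forms, and the fiber is rationally a wedge of spheres.
The cohomology of $\GL(q;\Z)$ enters here and is largely unknown. However, suitable
Hecke operators push onto the walls every class that does not come from invariant
forms, and the remaining classes can be handled by hand.

Several ingredients have earlier sources. The use of broken orbits follows Cohen,
Jones and Segal \cite{CJS}. In our case they form reductive Borel--Serre
compactifications, whose multiplicative structure and relation to $K$-theory were
studied by Clausen and Jansen \cite{CJ}. The summand of the cohomology of an
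arithmetic group on which Hecke operators act as on constants was determined by
Franke \cite{Franke}; we reach it through a theorem of Zucker \cite{Zucker}.
Invariant forms at infinity, and the compactly supported classes they generate,
are studied in \cite{Brown,BCGP,PW}. Theorem \ref{theo:main} is a topological
analogue of the Golod property of local rings.

Section \ref{sec:broken} introduces broken lines, Section \ref{sec:walls} walls,
and Section \ref{sec:forms} differential forms and Hecke operators. The cohomology
of the fiber is studied in Section \ref{sec:fiber} and counted in Section
\ref{sec:count}. The theorems are proved in Section \ref{sec:homotopy}, and
Section \ref{sec:open} lists some questions.

\section{Broken lines}\label{sec:broken}

\subsection{Norms and height}

Fix $n\geqslant2$. The norms, or successive minima,
$N_1\leqslant\dots\leqslant N_n$ are continuous functions $\chab\to[0,\infty]$
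\cite[\S2.2]{Kloeckner}. We define the \emph{height} by $\hgt=\sum_i(1+N_i)^{-1}$.
The height of a vector subspace is its dimension. For any other $\Gamma$, the
height of $\lambda\Gamma$ is a strictly decreasing function of $\lambda>0$.

\subsection{Degenerate lattices}

Let $L_q=\SL(q;\R)/\SL(q;\Z)$ be the space of homothety classes of lattices of
$\R^q$. A lattice can be written $oyu\Z^q$ with $o\in\Or(q)$, $y$ positive diagonal
and $u$ upper unitriangular. Put $\tau_i=y_i/y_{i+1}$. The \emph{Iwasawa
coordinates} $(o,\tau,u)$, with the $\tau_i$ allowed to vanish, give local charts
of the Borel--Serre compactification of $L_q$, a manifold with corners.

A point at which $\tau_i=0$ exactly for $i\in I$ determines the flag
$(o\R^i)_{i\in I}$. Through the diagonal blocks, it also determines a homothety
class of lattices in each graded piece. Keeping only these data defines a quotient
$\bar L_q$, the \emph{reductive Borel--Serre compactification}. It has one stratum
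for each $I$, and the standard flag gives embeddings
$\bar L_q\times\bar L_{q'}\to\bar L_{q+q'}$. We use two facts from reduction theory
\cite{BS,BJ}, \cite[\S\S1 and 3.1]{Zucker}.
\begin{itemize}
\item[(R1)] The space $\bar L_q$ is compact and metrizable, and is covered by the
Siegel set $\{0\leqslant\tau_i\leqslant2,\ |u_{ij}|\leqslant1/2\text{ for }i<j\}$.
\item[(R2)] A point of the stratum $I$ has a basis of neighborhoods whose inverse
images in the Borel--Serre compactification have the form
$D\times[0,\varepsilon)^I\times\mathcal N$. Here $D$ is a ball in the stratum and
$\mathcal N$ is a compact connected nilmanifold, parametrized by the off-diagonal
blocks of $u$. The maps $\phi_\lambda$ that multiply the $\tau_i$, $i\in I$, by
$\lambda\in[0,1]$ deform these neighborhoods onto $D$.
\end{itemize}

\subsection{A model over the simplex}

A \emph{broken line} is a flag $V_0\subsetneq\dots\subsetneq V_l$ of subspaces of
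$\R^n$, $l\geqslant0$, with a homothety class of lattices in each $V_i/V_{i-1}$.
Its \emph{trace} is the subset of $\chab$ formed by the $V_i$ and by the inverse
images in $V_i$ of all these lattices. The height maps the trace bijectively onto
$[\dim V_0,\dim V_l]$.

A \emph{face} is a non-empty subset $a=\{a_0<\dots<a_k\}$ of $\{0,\dots,n\}$.
It defines a face $\Delta_a$ of $\Delta^n$, whose barycentric coordinates are
denoted by $x_0,\dots,x_n$. The \emph{blocks} of $a$ are the intervals of integers
$(a_{i-1},a_i]$, of sizes $q_i=a_i-a_{i-1}$. Put
\begin{gather*}
\Or_a=\Or(a_0)\times\Or(q_1)\times\dots\times\Or(q_k)\times\Or(n-a_k),\\
\bar L_a=\bar L_{q_1}\times\dots\times\bar L_{q_k},\qquad
M_a=\Or(n)\times_{\Or_a}\bar L_a .
\end{gather*}
Thus $M_a$ is the space of broken lines that run from dimension $a_0$ to dimension
$a_k$ and contain a subspace of each dimension $a_i$. For $a\subset b$, truncation
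gives a map $M_b\to M_a$. Let $\cB$ be the space obtained by gluing the
$\Delta_a\times M_a$ along these maps.

\begin{prop}\label{prop:broken}
The map $\cB\to\chab$ that sends $(x,\gamma)$ to the point of height $\sum ix_i$
on the trace of $\gamma$ is continuous and induces an isomorphism in cohomology.
\end{prop}

\begin{proof}
For continuity it suffices to consider the corresponding map
$\bar L_q\times[0,q]\to\chab(\R^q)$. Consider the $(o,\tau,u,y)$ with $(o,\tau,u)$
in the Siegel set, $y\in[0,\infty]^q$ and $y_i=\tau_iy_{i+1}$, the last condition
being void when $(\tau_i,y_{i+1})=(0,\infty)$. They form a compact set. The zero
entries of $y$ come first and the infinite ones last. Define $oyu\Z^q$ by letting
the former contribute factors $\R$ and by discarding the columns of the latter.
Since $yu$ is triangular, this subgroup depends continuously on the data, and it
runs over the trace when $y$ varies. So the pairs $(\gamma,\Gamma)$ with $\Gamma$
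on the trace of $\gamma$ form a compact set. The continuous bijection
$(\gamma,\Gamma)\mapsto(\gamma,\hgt\Gamma)$ from this set to $\bar L_q\times[0,q]$
is therefore a homeomorphism.

Let $\Gamma$ have dimension $m$ and rank $m'$. A broken line through $\Gamma$
contains subspaces of dimensions $m$ and $m'$. In the fiber over $\Gamma$ we can
thus keep $\gamma$ fixed and move $x$ linearly to the unique point of
$\Delta_{\{m,m'\}}$ with $\sum ix_i=\hgt\Gamma$. At the end $\gamma$ is truncated to
the orbit of $\Gamma$, so the fiber is contractible. Both spaces are compact ANRs,
by (R2) and Theorem \ref{theo:K}, and the Vietoris--Begle theorem applies.
\end{proof}

\section{Walls}\label{sec:walls}

Cohomology has real coefficients unless otherwise stated. By an algebra we mean a
commutative differential graded algebra, and by a model of a space an algebra
weakly equivalent to its real Sullivan forms \cite{FHT}. On a compact ANR, the
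sections of a fine resolution of $\R$ by sheaves of algebras form a model, in a
natural way.

A \emph{diagram} $\cD$ consists of a cochain complex $\cD_a$ for each face, with
compatible maps $\cD_a\to\cD_b$ for $a\subset b$. We write $H(\cD)$ for the
cohomology of the \v Cech complex $\Tot\cD=\bigoplus_a\cD_a[-k]$. Let $\DR(\cD)$ be
the complex of compatible families in $\prod_a\Omega^*(\Delta_a)\otimes\cD_a$.
Integration is a quasi-isomorphism $\DR(\cD)\to\Tot\cD$. If $\cD$ is a diagram of
models of a diagram of spaces, then $\DR(\cD)$ is a model of the space obtained by
gluing as above \cite{Dupont}.

For $1\leqslant j\leqslant n$, a face \emph{crosses} $j$ if $a_0<j\leqslant a_k$.
Let $\cD(j)\subset\cD$ be the subdiagram supported on these faces. A \emph{wall
class} is an element of the sum of the images of the maps $H(\cD(j))\to H(\cD)$.
Put $\theta_j=x_0+\dots+x_{j-1}$.

\begin{lemm}\label{lemm:wall}
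Let $\cD$ be a diagram of algebras such that $H^0(\cD)=\R$ and every class of
positive degree is a wall class. Then there is a quasi-isomorphism of algebras
$\R\oplus H^{>0}(\cD)\to\DR(\cD)$, where the source has zero differential and zero
products in positive degree. The image of $H^{>0}(\cD)$ vanishes at the vertices
of $\Delta^n$.
\end{lemm}

\begin{proof}
The set $\{0<\theta_j<1\}$ is the product of $(0,1)$ with the polytope
$\Delta_{\{0,\dots,j-1\}}\times\Delta_{\{j,\dots,n\}}$, whose faces correspond to
the faces crossing $j$. By de Rham's theorem on this polytope, any class coming
from $H(\cD(j))$ is represented by $f_j(\theta_j)\,d\theta_j\wedge\beta$. Here
$\beta$ is a closed compatible family on the polytope, and $f_j$ is any bump
function on $(0,1)$ of integral $1$.

Choose the $f_j$ with disjoint supports placed in decreasing order. Since
$\theta_1\leqslant\dots\leqslant\theta_n$, forms attached to different $j$ have
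disjoint supports. Two forms attached to the same $j$ share the factor
$d\theta_j$. So all products of such forms vanish, and it remains to represent a
basis of $H^{>0}(\cD)$ by sums of them.
\end{proof}

\section{Differential forms}\label{sec:forms}

\subsection{Tame forms}

Give $L_q$ a right-invariant metric. For $g=oyu$ with $\det y=1$ we have
\begin{equation}\label{eq:MC}
o^{-1}(dg\,g^{-1})o=o^{-1}do+dy\,y^{-1}+\eta,\qquad
\eta_{ij}=\tau_i\cdots\tau_{j-1}(du\,u^{-1})_{ij}.
\end{equation}
So a form is bounded exactly when it has bounded coefficients in the coframe made
of the $d\tau_i/\tau_i$ and the entries of $o^{-1}do$ and $\eta$. Call a form
$\omega$ \emph{tame} if it extends smoothly to the Borel--Serre compactification
and $\omega$, $d\omega$ are bounded. For smooth forms, boundedness amounts to the
divisibility of coefficients by monomials in $\tau$. Hence tameness is preserved
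by $\Or(q)$ and by the associated contractions. We define tame forms on products
of spaces $L_q$ in the same way.

\begin{lemm}\label{lemm:tame}
Tame forms are the sections of a fine resolution of $\R$ on $\bar L_q$. The same
holds for products, and for $\SO(q)$-basic tame forms on $\bar L_q/\SO(q)$.
Setting $\tau_q=0$ restricts tame forms on $L_{q+q'}$ to tame forms on
$L_q\times L_{q'}$.
\end{lemm}

\begin{proof}
Work in a neighborhood as in (R2). Bump functions on $D\times[0,\varepsilon)^I$ are
tame, which gives partitions of unity. Write a tame form as
$\omega=\omega'+\omega''$, where $\omega''$ gathers the terms that contain an entry
of $\eta$ outside the diagonal blocks. By \eqref{eq:MC},
$\|\phi_\lambda^*\omega''\|_\infty=O(\lambda)$. Applying this to $\omega$ and
$d\omega$ shows that $\phi_0^*\omega$ is pulled back from $D$.

Let $\Theta=\sum_{i\in I}\tau_i\,\partial/\partial\tau_i$, a bounded vector field.
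The form $G\omega=\int_0^1\phi_\lambda^*\iota_\Theta\omega\,d\lambda/\lambda$ is
smooth, and $dG\omega+Gd\omega=\omega-\phi_0^*\omega$. The above estimate shows that
$G\omega''$ is bounded. The form $G\omega'$ is locally bounded because it is smooth
and involves only differentials of coordinates on $D\times[0,\varepsilon)^I$.
Thus $G$ preserves tameness, and the Poincar\'e lemma follows from that on $D$.
The argument applies to products, and commutes with $\Or(q)$.

Finally, take $I=\{q\}$ in $L_{q+q'}$. The form $\phi_0^*\omega$ comes from the
stratum, is smooth in Iwasawa coordinates, and is bounded since the
$\phi_\lambda^*\omega$ are uniformly bounded. The same holds for $d\omega$.
\end{proof}

Let $E_q^+$ and $E_q^-$ be the spaces of $\SO(q)$-basic tame forms on which
$\Or(q)$ acts trivially and by the determinant, respectively. Let
$J_q^\pm$ be the corresponding spaces of right-invariant basic forms. For odd $q$
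we have $E_q^-=0$, since $-1$ acts trivially on $L_q$.

Split $dg\,g^{-1}=\kappa+S$ into its antisymmetric and symmetric parts. Then
$\kappa$ is a connection for the action of $\Or(q)$. Let $e_q$ be its Euler form,
with $e_q=0$ for odd $q$, and put $\omega_j=\tr S^{2j-1}$ for odd $j\geqslant3$.
Invariant basic forms are closed and represent the cohomology of the compact dual
$\SU(q)/\SO(q)$. This gives the classical description \cite[\S10]{Borel}
\[J_q^+=\Lambda(\omega_j: j\text{ odd},\ 3\leqslant j\leqslant q),\qquad
J_q^-=e_qJ_q^+,\]
where $J_q^-$ is free of rank one over $J_q^+$ for even $q$. The Pontryagin forms of
$\kappa$ vanish, as do $e_q^2$ and the $\omega_j$ with $j>q$.

\begin{lemm}\label{lemm:inv}
The forms $\kappa$, $e_q$ and $\omega_j$ are tame. On $L_q\times L_{q'}$, the forms
$\kappa$, $e_{q+q'}$ and $\omega_j$ of $L_{q+q'}$ restrict to $\kappa\oplus\kappa$,
$e_q\otimes e_{q'}$ and $\omega_j\otimes1+1\otimes\omega_j$.
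\end{lemm}

\begin{proof}
These forms and their differentials are invariant, hence bounded. For $\kappa$,
and thus for the Euler form, the rest is read from \eqref{eq:MC}. The form
$\omega_j$ has at worst logarithmic poles, with coefficients polynomial in $\tau$.
Modulo $\tau_i$, the matrix $o^{-1}So$ is block diagonal. Each block is the sum of
a traceless part $S'$, which does not involve $\tau_i$, and of a scalar $1$-form
$\zeta$. We have $(S'+\zeta)^2=S'^2$ and $\tr S'^{2j-2}=0$, so that
$\tr(S'+\zeta)^{2j-1}=\tr S'^{2j-1}$. Hence $\omega_j$ has no pole along
$\tau_i=0$ and restricts as stated.
\end{proof}

\subsection{Hecke operators}

Using the right-invariant coframe, view forms on $L_q$ as vector-valued functions.
Let $T(m)f(\Gamma)$ be the sum of the $f(\Gamma')$ over the lattices
$\Gamma'\supset\Gamma$ of index $2^m$. Define $T_i$ likewise by the condition
$\Gamma'/\Gamma\cong(\Z/2)^i$. These operators commute with each other, with $d$,
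with $\Or(q)$ and with multiplication by invariant forms. They are sums of right
translations by rational upper triangular matrices, so they preserve tameness.
By Tamagawa's identity \cite[Theorem 3.21]{Shimura},
\[\Big(\sum_{m\geqslant0}T(m)X^m\Big)^{-1}
=P_q(X):=\sum_{i=0}^q(-1)^i2^{i(i-1)/2}T_iX^i .\]
On invariant forms $P_q(X)$ acts as $\prod_{j=1}^q(1-2^{j-1}X)$.

Suppose that $\Gamma$ is an extension of $\Gamma_2$ by a lattice $\Gamma_1$ of rank
$q$. The number of $\Gamma'\supset\Gamma$ that induce given lattices
$\Gamma_1'\supset\Gamma_1$ and $\Gamma'_2\supset\Gamma_2$ is
$[\Gamma_2':\Gamma_2]^q$. Therefore restriction to $L_q\times L_{q'}$ intertwines
\begin{equation}\label{eq:hecke}
P_{q+q'}(X)\qquad\text{and}\qquad P_q(X)\otimes P_{q'}(2^qX).
\end{equation}

We need two theorems.
\begin{itemize}
\item (Zucker \cite[Theorem 1 and \S3.1]{Zucker}.) For large finite $p$, the forms
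$\omega$ with $\omega$ and $d\omega$ in $L^p$ define a fine resolution of $\R$ on
the reductive Borel--Serre compactification of an arithmetic locally symmetric
space. For $\bar L_q/\SO(q)$ one takes invariants in a finite cover.
\item (Clozel, Oh and Ullmo \cite{COU}.) For $q\geqslant2$ there are $C,\delta>0$
such that the Hecke operator of a double coset of degree $M$ has norm at most
$CM^{1-\delta}$ on the functions of mean zero in $L^2(L_q)$.
\end{itemize}

\begin{prop}\label{prop:gap}
There is a Hecke-stable decomposition $H(E_q^\pm)=J_q^\pm\oplus Q_q^\pm$ such that
$P_q(X)$ is invertible on $Q_q^\pm$ whenever $|X|\leqslant2^{1-q}$ or
$|X|\geqslant1$.
\end{prop}

\begin{proof}
The case $q=1$ is trivial. Taking the mean value is a Hecke-equivariant projection
$E_q^\pm\to J_q^\pm$. It kills exact forms, by Stokes' theorem for integrable forms
on a complete manifold. Let $Q_q^\pm$ be its kernel in cohomology, and let $\omega$
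be a closed tame form of mean zero.

The operator $T(m)$ has degree $O(2^{m(q-1)})$ and involves $O(m^q)$ double cosets.
Hence $\|T(m)\omega\|_\infty=O(2^{m(q-1)})$, and
$\|T(m)\omega\|_2=O(2^{m(q-1-\delta')})$ for some $\delta'>0$. By H\"older's
inequality,
\[\|T(m)\omega\|_p=O\big(2^{m(q-1-2\delta'/p)}\big).\]
By Lemma \ref{lemm:tame} and Zucker's theorem, $H(E_q^+\oplus E_q^-)$ is the
$L^p$-cohomology for large $p$. By regularization, the latter can be computed with
measurable forms. As it is finite-dimensional, $d$ has closed range, and the $L^p$
norm induces a norm on cohomology. So $\sum T(m)X^m$ converges on $Q_q^\pm$ for
$|X|\leqslant2^{1-q}$, and inverts $P_q(X)$ there.

The same argument applies with sublattices in place of overlattices. This exchanges
$T_i$ and $T_{q-i}$, and so replaces $P_q(X)$ by a non-zero multiple of
$X^qP_q(2^{1-q}/X)$. We get the range $|X|\geqslant1$.
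\end{proof}

\subsection{A model of the fiber}

Write $H^*(B\SO(m))=C_m^+\oplus C_m^-$, where $C_m^+=\R[p_i:0<2i\leqslant m]$ and
$C_m^-$ is the multiple of $C_m^+$ by the Euler class. For $m=0$ we agree that
$C_0^\pm=\R$. Let $E_a^\pm$ be the space of basic tame forms on
$L_{q_1}\times\dots\times L_{q_k}$ that have sign $\pm$ under each $\Or(q_i)$, with
$E_a^\pm=\R$ if $k=0$. Put
\[R_a=R_a^+\oplus R_a^-,\qquad
R_a^\pm=C^\pm_{a_0}\otimes E_a^\pm\otimes C^\pm_{n-a_k}.\]
These algebras form a diagram $R$. Splitting a block acts by restriction. Adding an
outer block of size $q$ acts by the map $C_{m+q}^\pm\to C_m^\pm\otimes E_q^\pm$ that
preserves the Pontryagin classes and multiplies the Euler class by $e_q$.

Let $K_a=\Or_a\cap\SO(n)$. The Borel construction of the $\SO(n)$-space $M_a$ is that
of the $K_a$-space $\bar L_a$. By Lemma \ref{lemm:tame}, it is modelled by the Weil
complex of equivariant tame forms. Evaluation on the connections $\kappa$ is a
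quasi-isomorphism from this complex to $R_a$, by Cartan's theorem on locally free
actions \cite[Chapter 5]{GS}. It is natural in $a$ by Lemma \ref{lemm:inv}.
Thus $\DR(R)$ is a model of the Borel construction of $\cB$.

Let $p_i$ and $\bar p_i$ be the Pontryagin classes of the first and last factors of
$R_a$, and let $e$ be the product of the Euler classes and forms of all factors.
These are compatible families. The universal Euler and Pontryagin classes of
$\SO(n)$ map to $e$ and $\sum_mp_m\bar p_{i-m}$. By Proposition \ref{prop:broken},
adjoining to $\DR(R)$ primitives of the polynomial generators of $H^*(B\SO(n))$ gives
a model $\mathcal A$ of $\chab$.

Let $\omega_j^{(i)}$ be the form $\omega_j$ on the $i$-th block. Define cocycles
$c_j\in\DR(R)$ of degree $2j$, for $2\leqslant j\leqslant n$, by
\[c_j=p_{j/2}\quad(j\text{ even}),\qquad
c_j|_{\Delta_a}=\sum_{i=1}^kd\theta_{a_i}\wedge\omega_j^{(i)}\quad(j\text{ odd}).\]
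The algebra we want to understand is obtained from $\mathcal A$ by adjoining
primitives of $c_2,\dots,c_n$. To describe it, put
\[\cF_a=R_a\otimes\Lambda(z_2,\dots,z_n)\otimes
\Lambda(\bar z_j:j\text{ even},\ 2\leqslant j<n)\otimes\Lambda(\epsilon).\]
Here $z_j$ and $\bar z_j$ have degree $2j-1$, and $\epsilon$ has degree $n-1$ and is
present only for even $n$. The differential is given by
\[dz_{2i}=p_i,\qquad d\bar z_{2i}=\bar p_i,\qquad d\epsilon=e,\qquad
dz_j=0\quad(j\text{ odd}).\]
For $a\subset b$ the map $\cF_a\to\cF_b$ fixes the new generators, except that for odd
$j$ it sends $z_j$ to $z_j+\sum\omega_j^{(i)}$. The sum is over the blocks of $b$ above
$\max a$.

For odd $j$ the elements $z_j+\sum_i\theta_{a_i}\omega_j^{(i)}$ form a compatible
family with differential $c_j$. Also
$\bar z_{2i}+\sum_{m\geqslant1}z_{2m}\bar p_{i-m}$ is a primitive of the $i$-th
universal Pontryagin class. These triangular changes of generators show that
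\begin{equation}\label{eq:model}
\DR(\cF)\cong\big(\mathcal A\otimes\Lambda(\tilde z_2,\dots,\tilde z_n),\
d\tilde z_j=c_j\big).
\end{equation}

\section{Cohomology of the fiber}\label{sec:fiber}

This section is devoted to the following statement.

\begin{prop}\label{prop:walls}
We have $H^0(\cF)=\R$, and every class of positive degree in $H(\cF)$ is a wall class.
\end{prop}

\subsection{Reduction to invariant forms}

Consider on $\cF_a$ the operator
\[P(X)=\prod_{j\leqslant a_0\text{ or }j>a_k}(1-2^{j-1}X)\cdot
\bigotimes_{i=1}^kP_{q_i}(2^{a_{i-1}}X),\]
where $j$ ranges in $\{1,\dots,n\}$. By \eqref{eq:hecke} and the value of $P_q$ on
invariant forms, it is an endomorphism of the diagram $\cF$. Put $D_j=P(2^{1-j})$.
This operator vanishes on the faces that do not cross $j$, so
\begin{equation}\label{eq:Dj}
D_j(\cF)\subset\cF(j).
\end{equation}

A finite-dimensional space with commuting operators $D_1,\dots,D_n$ is a direct sum of
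subspaces on which each $D_j$ is either nilpotent or invertible. Its \emph{trivial
part} is the summand where all are nilpotent. For $m<m'$, its \emph{$(m,m')$-part} is
the summand where the first invertible one is $D_{m+1}$ and the last is $D_{m'}$.
Taking a part is an exact functor.

Let $\hat\cF\subset\cF$ be the subdiagram obtained by using the invariant forms
$J_{q_i}^\pm$ on every block. Let $\cF^{m,m'}\subset\cF$ be the subdiagram supported on
the faces containing $m$ and $m'$, with invariant forms on the blocks outside $(m,m']$.

\begin{lemm}\label{lemm:parts}
The trivial part of $H(\cF)$ is $H(\hat\cF)$. Its $(m,m')$-part is that of
$H(\cF^{m,m'})$, and consists of wall classes.
\end{lemm}

\begin{proof}
By the K\"unneth formula, $H(R_a^\pm)$ is a sum of tensor products in which each block
carries either $J^\pm$ or $Q^\pm$. On such a product, $D_j=0$ if $j$ lies in no block
carrying $Q^\pm$. If $j$ is the first or last element of a block carrying $Q^\pm$, then
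$D_j$ is invertible, by Proposition \ref{prop:gap} applied to each such block. So the
product lies in the trivial part if no block carries $Q^\pm$. Otherwise it lies in the
$(m,m')$-part, where $(m,m']$ is the smallest interval containing the blocks that carry
$Q^\pm$.

This proves the analogues of the first two claims for each $R_a$. They pass to $\cF$
through the finite filtrations by the number of exterior generators and by the
dimension of faces. The last claim follows from \eqref{eq:Dj}.
\end{proof}

\subsection{A bar complex}

Let $\cX\subset\hat\cF$ be the subdiagram with zero differential
\[\cX_a=J^+_{q_1}\otimes\dots\otimes J^+_{q_k}\otimes\Lambda(z_j:j\text{ odd}).\]
Let $\Lambda$ be the exterior algebra on generators $\xi_j$ of degree $2j-1$, for odd
$j\in[3,n]$. Let $\Lambda_q$ be the subalgebra generated by the $\xi_j$ with
$j\leqslant q$. By Lemma \ref{lemm:inv}, the dual of $\Tot\cX$ is spanned by symbols
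\[(a;[f_1|\dots|f_k]f),\qquad f_i\in\Lambda_{q_i},\quad f\in\Lambda,\]
with the bar differential. Deleting $a_0$ applies the augmentation to $f_1$, deleting
an inner vertex multiplies two neighbors, and deleting $a_k$ replaces $f$ by $f_kf$.

When $n$ is even, we write $\cD^\od$ for the subdiagram of $\cD$ supported on the faces
having an odd vertex, and put $\cD^\ev=\cD/\cD^\od$. Let $\cY$ denote $\cX$ or, for even
$n$, any of $\cX$, $\cX^\od$, $\cX^\ev$. Let $\cY_{<j}$ and $\cY_{\geqslant j}$ be its
quotients supported on the faces contained in $[0,j)$ and in $[j,n]$. Put
$j_0=\lceil n/2\rceil$.

\begin{lemm}\label{lemm:half}
In positive degree, the map $H(\cY)\to H(\cY_{<j})$ vanishes for $j\leqslant j_0$, and
the map $H(\cY)\to H(\cY_{\geqslant j})$ vanishes for $j\geqslant j_0$.
\end{lemm}

\begin{proof}
Let $m\leqslant n/2$, and write $\Lambda=\Lambda_m\otimes\Lambda'$ with $\Lambda'$
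generated by the $\xi_j$, $j>m$. For $a\subset[0,m]$, $f\in\Lambda_m$ and
$f'\in\Lambda'$, consider
\[(a;[f_1|\dots|f_k]ff')\longmapsto\pm(a\cup\{n\};[f_1|\dots|f_k|f]f').\]
This makes sense because the new block has size at least $m$. With the usual signs, it
is a chain homotopy from the inclusion to a map with values in the span of the
$(\{n\};f')$. If $f'$ has positive degree, then $(\{n\};f')$ is a boundary, as one sees
from the boundaries of $(\{0,n\};[1]f')$ and $(\{0,n\};[f']1)$. For even $n$ all of
this preserves the faces with only even vertices, so it applies to the duals of
$\cX^\ev$ and $\cX^\od$ too. This proves the first claim.

The substitution $z_j\mapsto-z_j-\sum_{i=1}^k\omega_j^{(i)}$ identifies $\cX$ with its
image under the reflection $i\mapsto n-i$ of the vertices. The second claim follows.
\end{proof}

For $1\leqslant\alpha\leqslant n+1$ and $0\leqslant\gamma\leqslant n$, let
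$\cY[\alpha,\gamma]$ be the subdiagram supported on the faces with $a_0<\alpha$ and
$a_k\geqslant\gamma$.

\begin{lemm}\label{lemm:trunc}
Every class of positive degree in $H(\cY[\alpha,\gamma])$ is a wall class. The group
$H^0(\cY[\alpha,\gamma])$ is $\R$ if $(\alpha,\gamma)=(n+1,0)$ and $\cY\neq\cX^\od$, and
is zero otherwise.
\end{lemm}

\begin{proof}
A cocycle of degree $0$ is constant along edges, and vanishes as soon as one of the
vertices $0$, $n$ is omitted. This gives the second claim.

If $\alpha\leqslant\gamma$, all faces involved cross $\alpha$. Otherwise let $j$ be the
point of $[\gamma,\alpha]$ closest to $j_0$, so that $\cY(j)\subset\cY[\alpha,\gamma]$.
Take a class of positive degree. Its image in $H(\cY)$ vanishes on $\cY_{<j}$, by Lemma
\ref{lemm:half} or because $j=\gamma$. It vanishes on $\cY_{\geqslant j}$, by the same
lemma or because $j=\alpha$. Hence this image comes from $H(\cY(j))$, and after
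subtracting a wall class we may assume that it is zero.

Our class is then the coboundary of an element of
$H(\cY_{<\gamma})\oplus H(\cY_{\geqslant\alpha})$. Extend the two cocycles by zero.
Their coboundaries are supported on faces crossing $\gamma$ and $\alpha$ respectively.
\end{proof}

\subsection{End of the proof}

The algebra $\hat\cF_{\{0\}}$ contains $\Lambda(z_2,\dots,z_n)$ as a quasi-isomorphic
subalgebra, and we replace it by the latter. Let $\cK\subset\hat\cF$ be the subdiagram
of elements of sign $+$ that do not involve $\epsilon$. For odd $n$ it is all of
$\hat\cF$.

On a face $a\neq\{0\}$, the generators $z_{2i}$ with $2i\leqslant a_0$ and $\bar z_{2i}$
with $2i\leqslant n-a_k$ cancel the polynomial generators of $C^+_{a_0}$ and
$C^+_{n-a_k}$. The remaining generators are closed. Thus $\cK$ contains the facewise
quasi-isomorphic subdiagram
\begin{equation}\label{eq:K}
\bigoplus_{A,B}z_A\bar z_B\,\cX[\min A,\ n+1-\min B].
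\end{equation}
Here $A$ and $B$ run over the sets of even integers in $[2,n]$ and $[2,n-1]$,
$z_A=\prod_{j\in A}z_j$, $\bar z_B=\prod_{j\in B}\bar z_j$, and
$\min\varnothing=n+1$. Lemmas \ref{lemm:parts} and \ref{lemm:trunc} now prove
Proposition \ref{prop:walls} for odd $n$.

Let $n$ be even. On a face $a\neq\{0\}$ with only even vertices, $\hat\cF_a$ is free
over $\cK_a$ on $1,e\epsilon,e,\epsilon$. On a face with an odd vertex, $e=0$ and
$\hat\cF_a$ is free on $1,\epsilon$. So $\hat\cF$ is the direct sum of the diagram spanned
by $e,\epsilon$ and the diagram $\mathcal G$ spanned by $1,e\epsilon$. The former is
acyclic on the faces with only even vertices, hence quasi-isomorphic to
$\epsilon\cK^\od$. For the latter there is an exact sequence
\[0\to\cK\to\mathcal G\to e\epsilon\,\cK^\ev_*\to0,\]
where $\cK_*^\ev$ is $\cK^\ev$ with the face $\{0\}$ omitted. In \eqref{eq:K}, this
omission replaces $\gamma$ by $\max(\gamma,1)$. By Lemma \ref{lemm:trunc}, all classes of
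$\cK^\od$ and $\cK^\ev_*$ are wall classes.

Now $d(e\epsilon)=e^2$ vanishes on every face that has a block. So the sequence splits on
the faces crossing any given $j$, and every class of $e\epsilon\,\cK^\ev_*$ lifts to a
wall class of $\mathcal G$. This completes the proof of Proposition \ref{prop:walls}. It
also shows that for even $n$
\begin{equation}\label{eq:even}
H(\hat\cF)\cong H(\cK)\oplus\epsilon H(\cK^\od)\oplus e\epsilon H(\cK^\ev_*).
\end{equation}

\section{Counting the spheres}\label{sec:count}

\subsection{The formula}

For a set $I$ of integers put $\|I\|=\sum_{j\in I}(2j-1)$. For $2\leqslant\nu\leqslant n+1$
define series in $s,t,v$ by
\begin{gather*}
\mathsf A_\nu=1+\sum_At^{\|A\|}(1+ts^{\min A}),\qquad
\mathsf B_\nu=1+\sum_Bt^{\|B\|}(1+ts^{\min B}),\\
\mathsf L_\nu=1+\sum_It^{\|I\|},\qquad
\mathsf Y_\nu=\Big(1-vt\sum_It^{\|I\|}s^{\max I}\Big)^{-1}.
\end{gather*}
The sums run over the non-empty sets $A\subset[\nu,n]$ and $B\subset[\nu,n-1]$ of even
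integers, and $I\subset[\nu,n]$ of odd integers. Put
$\mathsf G_\nu=\mathsf A_\nu\mathsf B_\nu\mathsf L_\nu\mathsf Y_\nu$, and for
$\nu\leqslant n$ expand
\[b_\nu=\frac{\mathsf G_\nu-\mathsf G_{\nu+1}}{1+ts^\nu v^{\nu\bmod2}}
=\sum_{w,l}b_{\nu,w,l}(t)\,s^wv^l .\]
Let $U_1$, $U_2$ and $U_{12}$ be the sums of the $b_{\nu,w,l}$ over the triples that
satisfy respectively the first, the second, and both of the conditions
\begin{equation}\label{eq:alive}
w\leqslant n<w+\nu,\qquad\qquad w+l\leqslant n<w+l+\nu .
\end{equation}

The arithmetic input consists of the polynomials
\[h_q^\pm(t)=\sum_i\dim H^i(\GL(q;\Z);\chi_q^\pm)\,t^{q(q+1)/2-i},\]
where $\chi_q^+=\det^{q+1}$ and $\chi_q^-=\det^q$. Put
$\mathsf H^\pm=1+\sum_{q\geqslant1}h_q^\pm s^q$, $\rho^+=1+st$ and $\rho^-=1+s^2t^3$.
For a series $f(s,t,v)$ write $f^+=f(s,t,1)$ and $f^-=f(st,t,st)$. Let $V^\pm$ be the
coefficient of $s^n$ in
\[(\mathsf A_2\mathsf B_2\mathsf L_2)^\pm\,
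\frac{\mathsf H^\pm-\rho^\pm\mathsf Y_2^\pm}{(\rho^\pm)^2}.\]

\begin{prop}\label{prop:count}
The Poincar\'e polynomial of $H(\cF)$ is $1+w_n$, where $w_n=U_1+V^+$ for odd $n$, while
for even $n$
\begin{align*}
w_n={}&U_1+t^{n-1}(U_1-U_{12})+t^n(U_2-U_{12})+t^{2n-1}U_2\\
&+t^{2n}(\sigma_n-1)+(1+t^{n-1})(V^++V^-).
\end{align*}
\end{prop}

The proof occupies the next two subsections. We shall see in Section
\ref{sec:homotopy} that this $w_n$ is the polynomial of the introduction.

\subsection{The trivial part}

Let $\mathsf M=\bigoplus_{q\geqslant0}s^q\Lambda_q\subset\Lambda[s]$, and call the exponent
of $s$ the weight. The dual of $\Tot\cX[\alpha,n+1-\beta]$ is the part of weight $n$ of
the bar complex that computes
\[\Tor^{\mathsf M}\big(\R[s]/s^\alpha,\ \Lambda[s]/s^\beta\big).\]
A quotient by $s^{n+1}$ has no effect in this weight, and we omit it.

The algebra $\mathsf M$ is free over $\R[s]$ on $1$ and the $s^{\max I}\xi_I$. So we may
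use instead the bar complex $\Phi$ of $(\R[s],\mathsf M,\Lambda[s])$ relative to $\R[s]$,
tensored with the Koszul complexes of $s^\alpha$ and $s^\beta$. The complex $\Phi$ is
free over $\R[s]$ on the words $[\xi_{I_1}|\dots|\xi_{I_l}]\xi_I$ with all
$I_i\neq\varnothing$. Such a word has \emph{length} $l$ and weight $\sum_i\max I_i$. The
differential merges two neighbors and multiplies by the power of $s$ that restores the
weight.

Let $\Phi_\mu$ be the summand spanned by the words in which the smallest index is $\mu$.
There the differential has the form $s^\mu d'$. Modulo $s$, the map $d'$ only merges a
letter $[\xi_\mu]$ with a neighbor. Fix the word that remains when all the $\xi_\mu$ are
erased. We are left with the iterated bar complex of
$\R\otimes^{\mathbb L}_\Xi\Xi\otimes^{\mathbb L}_\Xi\dots\otimes^{\mathbb L}_\Xi\Xi\simeq\R$,
where $\Xi=\Lambda(\xi_\mu)$, minus its unique word without $\xi_\mu$. So $(\Phi_\mu,d')$
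is acyclic modulo $s$, hence contractible. It follows that $\Phi_\mu$ is a sum of
Koszul complexes of $s^\mu$, with generators homogeneous in weight, degree and length.

A tensor product of Koszul complexes of powers of $s$ is a sum of copies of the one
with the smallest exponent $\nu$. To see this, replace each other Koszul generator
$g_{\nu'}$ by $g_{\nu'}-s^{\nu'-\nu}g_\nu$. We give $g_\alpha,g_\beta$ length $0$ and $g_\mu$
length $1$, and let a replaced generator keep its length.

By \eqref{eq:K}, the dual of $H(\cK)$ is thus the homology in weight $n$ of a direct sum
of $\R[s]$ and of complexes with two generators, $dg'=s^\nu g$. Here $\nu$ is the smallest
index occurring in $A$, $B$ or the word. Let $s,t,v$ record weight, degree and length.
Then $\mathsf G_\nu$ counts the generators in which all indices are at least $\nu$, so
$b_\nu$ counts the generators $g$ of the complexes of exponent $\nu$. Such a complex
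contributes one class, in the degree of $g$, exactly under the first condition of
\eqref{eq:alive}. Hence $H(\cK)$ has Poincar\'e polynomial $1+U_1$.

For even $n$, passing to $\cK^\ev$ replaces $\mathsf M$ and the two modules by their parts
of even weight. In the relative bar complex this gives the subcomplex spanned over
$\R[s^2]$ by the $s^lg$, where $g$ is a generator and $l$ its length. Since $\alpha,\beta$
are even and $\mu$ is odd, the above changes of generators preserve this description.
As $w+l$ and $n$ are even, a complex with two generators contributes to $H(\cK^\ev)$
exactly under the second condition of \eqref{eq:alive}. When both conditions hold, the
two classes correspond to each other.

So $H(\cK^\ev)$ and $H(\cK^\od)$ have Poincar\'e polynomials $1+U_2$ and
$U_1-U_{12}+t(U_2-U_{12})$. Wall classes vanish on the face $\{0\}$, so by Lemma
\ref{lemm:trunc} that of $H(\cK_*^\ev)$ is $U_2+t(\sigma_n-1)$. With \eqref{eq:even},
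this gives all the terms of $w_n$ that do not involve $V^\pm$.

\subsection{The other parts}

Let $\cZ_q^\pm=\bigoplus E_a^\pm[-k]$, the sum being over the faces with $a_0=0$ and
$a_k=q$. Up to a shift by one, this is the Mayer--Vietoris complex of $\bar L_q/\SO(q)$
relative to its boundary. Hence $H^i(\cZ_q^\pm)=H_c^{i-1}(L_q/\SO(q))^\pm$. A reflection
reverses the orientation of $L_q/\SO(q)$ exactly when $q$ is even. By Poincar\'e duality,
$H(\cZ^\pm_q)$ therefore has Poincar\'e polynomial $h_q^\pm$. Let $Z_q^\pm$ be that of its
$(0,q)$-part, and put $\mathsf Z^\pm=\sum_qZ_q^\pm s^q$.

The differential of the relative bar complex vanishes modulo $s$. So
$\Tor^{\mathsf M}(\R[s],\R)$ has series $\mathsf Y_2^+$, and
$\Tor^{\mathsf M}(\R[s]/s^\alpha,\R)$ has series $(1+ts^\alpha)\mathsf Y_2^+$. For the sign
$-$ we use the parts of even weight, and the Euler classes raise the degree by the
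weight. This is the substitution $f\mapsto f^-$. In particular the trivial parts of the
$H(\cZ_q^\pm)$ have series $\rho^\pm\mathsf Y_2^\pm$. The proof of Lemma
\ref{lemm:parts} applies to $\cZ_q^\pm$, and the complex of the faces through $m$ and $m'$
is a tensor product of three factors. Therefore
\begin{equation}\label{eq:H}
\mathsf H^\pm\equiv\rho^\pm\mathsf Y_2^\pm+(\rho^\pm\mathsf Y_2^\pm)^2\,\mathsf Z^\pm
\pmod{s^{n+1}}.
\end{equation}

In $\cF^{m,m'}$ replace $z_j$, for odd $j$, by $z_j+\sum\omega_j^{(i)}$, the sum being over
the blocks above $m'$. The new generators are fixed by all maps of the diagram. Leave
$\epsilon$ aside. Then the part of sign $\pm$ of $\Tot\cF^{m,m'}$ is the tensor product of
the exterior algebra on these generators, of $\cZ^\pm_{m'-m}$, and of two complexes
belonging to $[0,m]$ and $[m',n]$. As in \eqref{eq:K}, and by the previous paragraph,
these two complexes have cohomology series $(\mathsf A_2\mathsf Y_2)^\pm$ and
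$(\mathsf B_2\mathsf Y_2)^\pm$. Summing the $(m,m')$-parts, we get the coefficient of
$s^n$ in
\begin{equation}\label{eq:V}
(\mathsf A_2\mathsf B_2\mathsf L_2\mathsf Y_2^2)^\pm\,\mathsf Z^\pm ,
\end{equation}
which is $V^\pm$ by \eqref{eq:H}. For odd $n$ we have $V^-=0$.

For even $n$, adjoining $\epsilon$ forms the cone of multiplication by $e$. On the factor
$H(\cZ_q^\pm)$ this is the product with the Euler class of $L_q/\SO(q)$. That class is zero,
since a vector bundle with structure group $\SL(q;\Z)$ has zero real Euler class
\cite{Sullivan}. So $\epsilon$ contributes the factor $1+t^{n-1}$, and Proposition
\ref{prop:count} is proved.

\subsection{The smallest spheres}

\begin{lemm}\label{lemm:conn}
The polynomial $w_n$ is divisible by $t^n$. If $n\geqslant3$, it contains the monomials
$t^{2n+1}$ and $t^{2n+6}$. If $H^i(\SL(q;\Z);\Q)=0$ for all $q\geqslant2$ and
$i>\binom{q-1}2$, then $w_n$ is divisible by $t^{2n+1}$.
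\end{lemm}

\begin{proof}
Every monomial $s^wt^dv^l$ of $\mathsf A_\nu,\mathsf B_\nu,\mathsf L_\nu,\mathsf Y_\nu$
satisfies $d\geqslant2w$ and $l\leqslant w$. Applying this to $g'$, we see that the
monomials of $b_\nu$ satisfy $d+1\geqslant2(w+\nu)$. So $U_1$ is divisible by $t^{2n+1}$ and
$U_2$ by $t^{n+2}$. Hence all terms of $w_n$ that do not involve $V^\pm$ are divisible by
$t^{2n+1}$.

The monomials of the first factor of \eqref{eq:V} also satisfy $d\geqslant2w$. The group
$\SL(q;\Z)$ has virtual cohomological dimension $\binom q2$ \cite{BS}, so $h_q^\pm$ and
$Z_q^\pm$ are divisible by $t^q$. Thus $V^\pm$ is divisible by $t^n$.

Under the stronger hypothesis, $h_q^\pm$ is divisible by $t^{2q-1}$. Formula \eqref{eq:H},
used with a larger $n$, gives $t^2Z_q^+\leqslant h^+_{q+2}$ and
$t^6Z_q^-\leqslant h^-_{q+4}$ coefficientwise. So $Z_q^\pm$ is divisible by $t^{2q+1}$, and
$V^\pm$ by $t^{2n+1}$.

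Finally, $b_2\geqslant t^3\mathsf B_2\mathsf L_2\mathsf Y_2$ coefficientwise. For
$n\geqslant3$, the series $\mathsf L_2$ contains $1+t^5$, and one of $\mathsf B_2$,
$\mathsf Y_2$ contains a monomial of weight $n-1$ and degree $2n-2$. Thus
$U_1\geqslant t^{2n+1}(1+t^5)$.
\end{proof}

\subsection{Examples}

For $q=1,\dots,7$ the total Betti numbers of $\SL(q;\Z)$ are $1,1,1,2,2,6,5$; see
\cite{EGS} and the references there. The trivial parts account for all of them, so
$V^\pm=0$ for $n\leqslant7$. One finds $w_2=t^7$, in agreement with the Hopf fibration,
then $w_3=t(t^3+t^5+t^8)^2$ and
\begin{align*}
w_4={}&2t^9+3t^{11}+t^{12}+2t^{13}+2t^{14}+t^{15}+6t^{16}+t^{17}+4t^{18}\\
&+2t^{19}+2t^{20}+4t^{21}+4t^{23}+2t^{24}+t^{25}+t^{26}+2t^{28}+t^{31}.
\end{align*}

\section{Homotopy groups}\label{sec:homotopy}

\subsection{Proof of Theorem \ref{theo:main}}

We first make the classes $c_j$ rational. Take $n'>2n$. The inclusion
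$\R^n\subset\R^{n'}$ is modelled by restriction to the faces contained in $\{0,\dots,n\}$,
and this sends $c_j$ to $c_j$ for $j\leqslant n$. By \eqref{eq:model} and the first claim of
Lemma \ref{lemm:conn}, the ring $H^*(\chab(\R^{n'}))$ agrees with $\R[c_2,\dots,c_n]$ up to
degree $2n$. Choose rational generators of this ring in degrees $4,\dots,2n$, and restrict
them to $\chab$. They differ from the $c_j$ by an invertible triangular substitution,
which does not change the algebra \eqref{eq:model} up to isomorphism over $\mathcal A$.

These classes define a map $\chab\to\prod_{j=2}^nK(\Q,2j)=B\SU(n)_\Q$. By Theorem
\ref{theo:K}, $\chab$ has the homotopy type of a simply connected finite complex. So the
map comes from a map $\chab[1/N]\to B\SU(n)[1/N]$ for some $N$. Let $F$ be the homotopy
fiber of the latter. It is simply connected, its reduced homology is finitely generated
over $\Z[1/N]$, and $\DR(\cF)$ is a model of it.

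By Proposition \ref{prop:walls} and Lemma \ref{lemm:wall}, $F$ has the real minimal model of
a wedge of spheres. Its Hurewicz map is therefore onto over $\R$, hence over $\Q$. We get a
rational equivalence $W_n\to F$ from a finite wedge of spheres, counted by Proposition
\ref{prop:count}. Its cofiber has finite reduced homology over $\Z[1/N]$, so it becomes an
equivalence once $N$ is enlarged.

The connecting map $\SU(n)[1/N]\to F$ is modelled by evaluation at the vertex $0$,
\[\DR(\cF)\to\cF_{\{0\}}\to\Lambda(z_2,\dots,z_n).\]
By the last claim of Lemma \ref{lemm:wall}, it vanishes on rational homotopy groups. So
$\Omega\chab\to\SU(n)[1/N]$ is onto on these groups. Choose maps $S^{2j-1}\to\Omega\chab$,
$2\leqslant j\leqslant n$, that hit rational generators, and multiply them. The composite
\[S^3\times S^5\times\dots\times S^{2n-1}\to\Omega\chab\to\SU(n)[1/N]\]
is a rational equivalence, and becomes an equivalence when $N$ is enlarged again. After
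inverting $N$, the principal fibration $\Omega F\to\Omega\chab\to\SU(n)$ then has a
section, hence splits. \qed

\subsection{Proof of Theorem \ref{theo:count}}

The loop space $\Omega W_n$ has Poincar\'e series $(1-w_n(t)/t)^{-1}$. So (1) follows from
Theorem \ref{theo:main}, Proposition \ref{prop:count} and the Milnor--Moore theorem. If
$n\geqslant3$, then $W_n$ retracts onto $S^{2n+1}\vee S^{2n+6}$ by Lemma \ref{lemm:conn},
which gives (2). The vanishing hypothesis of that lemma is Deng's theorem
\cite[Theorem 1.1]{Deng}, which gives (3). \qed

\subsection{Proof of Theorem \ref{theo:primes}}

Let $Q(\Z)$ be Quillen's category. Its objects are the free abelian groups of finite rank,
and a morphism identifies the source with a subquotient of the target by direct summands.
Recall that $\Omega BQ(\Z)\simeq\Z\times B\GL(\Z)^+$ \cite[Chapter IV]{Weibel}.

Let $\Gamma(r)$ denote the subgroup generated by the elements of $\Gamma$ of norm at most
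$r$. If $\delta$ is small and $\Gamma'$ is close enough to $\Gamma$, then $\pi_0(\Gamma)$ is
identified with the subquotient $\Gamma'(\delta^{-1})/\Gamma'(\delta)$ of $\pi_0(\Gamma')$
\cite[\S4.2]{Kloeckner}. These identifications are locally constant along strata and
compatible with composition. So $\pi_0$ is a functor from the exit path category of $\chab$
to $Q(\Z)$. Since $\chab$ is conically stratified, the simplicial set of exit paths has the
homotopy type of $\chab$ \cite[Corollary A.9.4]{Lurie}. We obtain a map $\chab\to BQ(\Z)$.

The orbit of a lattice $\Gamma$ under homotheties is a path from $\R^n$ to $0$. This gives a
map $L_n\to\Omega\chab$, which extends to the plus construction $L_n^+$. In $BQ(\Z)$ the orbit
becomes the loop formed by the two morphisms that present $0$ as a subgroup and as a
quotient of $\Gamma$. Up to sign and translation, the composite
$L_n^+\to\Omega\chab\to\Omega BQ(\Z)$ is therefore the standard map
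\[L_n^+\to B\SL(n;\Z)^+\to B\GL(\Z)^+ .\]
The fibration $L_n\to B\SL(n;\Z)\to B\SO(n)$ has a simply connected base, so it remains a
fibration after the plus construction \cite[Chapter 6]{Berrick}.

Since $\ell$ is irregular, there is $k\equiv2\pmod 4$ such that $K_k(\Z)$ has $\ell$-torsion
\cite[Theorem VI.10.1]{Weibel}. For large $n$ we have $\pi_k(B\SL(n;\Z)^+)=K_k(\Z)$ by
homological stability, and $\pi_k(B\SO(n))$ is a $2$-group. Hence $\pi_{k+1}(\chab)_{(\ell)}$
maps onto $K_k(\Z)_{(\ell)}\neq0$. On the other hand, for large $n$ we have $\pi_k(\SU(n))=0$
by Bott periodicity, and $\pi_{k+1}(W_n)=0$ by the first claim of Lemma \ref{lemm:conn}. So
$\ell$ divides $N$. \qed

\section{Some open questions}\label{sec:open}

\begin{enumerate}
\item Bound the prime factors of $N$ in terms of $n$.
\item Determine the Whitehead products in $\pi_*(\chab)\otimes\Q$. Theorem \ref{theo:main}
presents this Lie algebra as an extension of an abelian one of dimension $n-1$ by a free
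one, but does not identify the extension. Is $\chab$ formal?
\item Is the inclusion $\chab(\R^n)\to\chab(\R^{n+1})$ an isomorphism on integral homotopy
groups up to degree $2n$? By Theorem \ref{theo:count}, this range cannot be increased when
$n\geqslant3$.
\end{enumerate}

\end{document}
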